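\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\lie}{\mathfrak}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[Divergence of spectral sums on stratified groups]{Almost everywhere divergence of spectral sums on stratified and Heisenberg-type groups}
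\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Carleson's theorem fails for sub-Laplacians. On many $2$-step stratified groups, including all Heisenberg-type groups with centre of dimension at least $3$ equipped with suitable sub-Laplacians, there is a continuous function, lying in every $L^p$, whose Bochner--Riesz means of order zero diverge almost everywhere. We also prove that the logarithmic convergence criterion of Meaney, M\"uller and Prestini is optimal, and that the $L^2$ localisation principle fails on a $2$-step group. Divergence carries over to an open class of sub-Laplacians on compact manifolds.
\end{abstract}

\maketitle

\section{Introduction}

The Bochner--Riesz means of order $\lambda\geq0$ associated with a nonnegative self-adjoint operator $\opL$ are the operators $(1-\opL/R)_+^\lambda$, $R>0$. For $\lambda=0$ they are the spectral sums
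\[
S_Rf=\mathbf 1_{[0,R]}(\opL)f .
\]
The basic question about them is Luzin's problem: does $S_Rf$ converge almost everywhere as $R\to\infty$ for every $f\in L^2$? For the Laplacian on $\RR$ the answer is affirmative, by Carleson's theorem \cite{Car}. On $\RR^d$, $d\geq2$, the problem is open.

In this paper $\opL$ is a homogeneous left-invariant sub-Laplacian on a stratified Lie group $G$. Mauceri and Meda \cite{MM} proved that means of any positive order converge almost everywhere on $L^2(G)$. The same is true on $L^p$ for some $p>2$ on Euclidean spaces (Carbery, Rubio de Francia and Vega \cite{CRV}), on Heisenberg groups (Gorges and M\"uller \cite{GM}) and on Heisenberg-type, or H-type, groups (Horwich and Martini \cite{HM}). See \cite{MNSS,Singh} for recent work on $L^p$ bounds. All these results require $\lambda>0$. For $\lambda=0$, the best general result is the following one from \cite{MMP}, which extends a Euclidean theorem of Carbery and Soria \cite{CS} (see also \cite{CDY}).

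\begin{thm*}[Meaney, M\"uller and Prestini]
Let $\opL$ be an invariant sub-Laplacian on a connected Lie group $G$. If $\log(2+\opL)f\in L^2(G)$, then $S_Rf\to f$ almost everywhere.
\end{thm*}

The logarithm comes from the Rademacher--Menshov inequality, which is valid for arbitrary orthogonal systems. One might hope to remove it for operators that, like the Laplacian on $\RR$, are invariant under translations and homogeneous under dilations. We show that this is impossible.

Let us say that $\opL$ has the \emph{divergence property} if there is $f\in C_0(G)\cap L^1(G)$ such that
\begin{equation}\label{eq:div}
\limsup_{R\to\infty}|S_Rf(x)|=\infty
\end{equation}
for almost all $x\in G$, and moreover, for each compact set $\Omega$, there is $f\in C_c(G)$ satisfying \eqref{eq:div} almost everywhere on $\Omega$. These functions belong to $L^p(G)$ for all $p\in[1,\infty]$.

\begin{thm}\label{thm:main}
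The divergence property holds in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item $G$ is an H-type group with centre of dimension at least $3$, and
\[
\opL=-(a^2X_1^2+a^{-2}X_2^2+X_3^2+\dots+X_{2m}^2),
\]
where $X_1,\dots,X_{2m}$ is a suitable orthonormal basis of the first layer and $a$ is any positive number other than $1$.
\item $G=G_0\times\RR$ and $\opL=\opL_0-\partial_t^2$, where $\opL_0$ is the distinguished sub-Laplacian on an H-type group $G_0$ with centre of dimension at least $2$.
\item $G$ is a free nilpotent group of step at least $2$ on at least $4$ generators, and $\opL$ is any sub-Laplacian.
\end{enumerate}
\end{thm}

A more general algebraic criterion is given in Theorem \ref{thm:criterion}. In step $3$ we can determine exactly how much regularity is needed: the theorem of Meaney, M\"uller and Prestini is best possible.

\begin{thm}\label{thm:sharp}
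Let $\opL$ be a sub-Laplacian on a free nilpotent group $G$ of step at least $3$ on at least $7$ generators. Let $w$ be a locally bounded Borel function on $[0,\infty)$ with $w(s)=o(\log s)$ as $s\to\infty$. Then the divergence property holds with functions $f$ that also satisfy $w(\opL)f\in L^2(G)$.
\end{thm}

On $\RR^d$, a substitute for Carleson's theorem is the localisation principle of \cite{CS}: if $f\in L^2$, then $S_Rf\to0$ almost everywhere off the support of $f$. It also holds on tori \cite{Ash}. Localisation on Heisenberg groups is studied in \cite{GJ}, and the question is raised for H-type groups in \cite{HM}. On general $2$-step groups, even this weaker statement is false.

\begin{thm}\label{thm:loc}
There is a sub-Laplacian on a $2$-step stratified group $G$ such that, for every ball $B$, some $f\in C_c(G)$ vanishes on $B$ and satisfies \eqref{eq:div} almost everywhere on $B$.
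\end{thm}

Since stratified groups are the local models of sub-Riemannian geometry, divergence does not depend on the presence of symmetries. Recall that a point is \emph{regular} for a system of vector fields if, for each $k$, the span of their commutators of length at most $k$ has constant dimension near that point.

\begin{thm}\label{thm:mfd}
Let $M$ be a closed connected manifold with a smooth positive measure. Let $X_1,\dots,X_d$, $d\geq4$, be smooth real vector fields satisfying H\"ormander's condition, and let $\opL=\sum_jX_j^*X_j$. Let $M_0$ be the set of regular points at which the $X_j$ and the $[X_j,X_k]$, $j<k$, are linearly independent. Then some $f\in C(M)$ satisfies \eqref{eq:div} almost everywhere on $M_0$.
\end{thm}

When $\dim M=d(d+1)/2$, the condition $M_0=M$ is stable under perturbations of the vector fields. It holds, for example, for the horizontal Laplacian on the frame bundle $\mathrm{SO}(d+1)$ of the sphere $S^d$.

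Let us describe the ideas. The classical divergent orthogonal series are rearranged Haar series and Menshov's series built from the Hilbert matrix (see \cite{KS}). Both rely on the freedom to choose the system and its ordering, whereas here $\opL$ prescribes both. The main point is to find such series inside representations of $G$.

On a $2$-step group, $\opL$ acts on each Landau level as a homogeneous Fourier multiplier in the central variables. If we subtract from a nonlinear homogeneous function its tangent linear function, we obtain approximately $\eta_2^2/\eta_1$. Each region $\{r<\eta_2^2/\eta_1<r'\}$ contains arbitrarily large discs. Hence the Haar-type construction that Karagulyan \cite{Kar} used for directional Hilbert transforms can be carried out. The subtraction can be realised either at a crossing of Landau levels, or by means of an additional Euclidean variable.

On a $3$-step group, a frequency variable can be driven slowly through a narrowly avoided crossing of three eigenvalues. The middle eigenvalue stays constant, while its eigenfunction changes sign. The spectral projections then look like cut-offs to half-lines conjugated by the Hilbert transform, which is Menshov's example.

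Our results do not settle Luzin's problem on $\RR^d$, on Heisenberg groups, or for the distinguished sub-Laplacian on an H-type group, which is the case $a=1$ excluded in Theorem \ref{thm:main}(i). We also do not know whether a full logarithm can be necessary in step $2$.

\subsection*{Structure of the paper}
Section \ref{s:prelim} collects standard facts. In Section \ref{s:red} we reduce divergence to the construction of `test sequences' in representations. Theorems \ref{thm:main}, \ref{thm:sharp}, \ref{thm:loc} and \ref{thm:mfd} are proved in Sections \ref{s:two}, \ref{s:three}, \ref{s:loc} and \ref{s:mfd} respectively.

\subsection*{Notation}
We use $|E|$ for the measure of a set, and give $\TT^2=(\RR/2\pi\ZZ)^2$ total measure $1$. We set $S_*f=\sup_R|S_Rf|$, and $S_R=0$ for $R<0$. On $\RR$, $\hat g(\xi)=\int e^{-iy\xi}g(y)\,dy$. The symbols $\lesssim$ and $\simeq$ denote inequality and equivalence up to constant factors. The letter $w$ always denotes a function as in Theorem \ref{thm:sharp}.

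\section{Analysis on stratified groups}\label{s:prelim}

\subsection{Sub-Laplacians and their functional calculus}
We refer to \cite{FS} and \cite[Section 2]{HM} for background. Let $G$ be a stratified group with dilations $D_r$ and homogeneous dimension $Q$. Let $\opL=-\sum_jX_j^2$, where the $X_j$ form a basis of the first layer $\lie g_1$, which we declare orthonormal. Write $|x|$ for the Carnot--Carath\'eodory norm and $B_r=\{|x|<r\}$. For a bounded Borel function $F$,
\[
F(\opL)f(x)=f*K_F(x)=\int_Gf(xy^{-1})K_F(y)\,dy .
\]
One has $\|K_F\|_2^2=c\int_0^\infty|F(s)|^2s^{Q/2-1}\,ds$ \cite{Chr}. Hence $f\mapsto S_Rf(x)$ is a bounded functional on $L^2(G)$, and $S_Rf(x)$ is continuous in $(R,x)$. In particular \eqref{eq:div} is equivalent to $S_*f(x)=\infty$.

By \cite{Hul}, if $F$ is a Schwartz function on $[0,\infty)$, then $K_F$ is a Schwartz function and, for some $k$ independent of $F$,
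\begin{equation}\label{eq:hul}
\int_G(1+|x|)|K_F(x)|\,dx\lesssim\max_{j\leq k}\,\sup_{s\geq0}\,(1+s)^k|F^{(j)}(s)| .
\end{equation}
Fix an even Schwartz function $\Phi$ with $\Phi(0)=1$ and $\hat\Phi$ compactly supported. By finite propagation speed and homogeneity, the kernel of $\Phi(\epsilon\sqrt\opL)$ is smooth, is supported in $B_{C\epsilon}$, and has $L^1$ norm independent of $\epsilon$.

\subsection{Monomial representations}
We call a continuous unitary representation $\pi$ of $G$ on $L^2(Y)$, with $Y$ $\sigma$-finite, \emph{monomial} if
\[
(\pi(x)h)(y)=c(x,y)\,h(y\cdot x),
\]
where $c$ is measurable, $|c|=1$, and $y\mapsto y\cdot x$ is a measurable, measure-preserving action. The right regular representation is an example. The operator $d\pi(\opL)$ is essentially self-adjoint on the smooth vectors. We call its closure $H$ a \emph{model} of $\opL$. For Schwartz functions $F$,
\begin{equation}\label{eq:calculus}
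F(H)=\int_GK_F(x)\,\pi(x^{-1})\,dx
\end{equation}
(see, e.g., \cite[Section 3]{Mar}).

\subsection{Smoothed spectral sums}
Fix a smooth function $\Psi$ with $\Psi(-\infty)=1$ and $\Psi(+\infty)=0$, such that $\Psi'$ is a Schwartz function with Fourier transform supported in $[-1/10,1/10]$. For a finite set $\cR\subseteq(0,\infty)$ and $\delta>0$, let
\[
\cM^H_{\cR,\delta}h=\max_{R\in\cR}\Bigl|\Psi\Bigl(\frac{H-R}{\delta}\Bigr)h\Bigr|,\qquad
\Lambda(\cR,\delta)=\#\cR+\max\cR+\delta+\delta^{-1}.
\]
We omit the indices when they are clear. Since $\Psi((\opL-R)/\delta)=-\int\Psi'(s)S_{R+\delta s}\,ds$, we have
\begin{equation}\label{eq:RM}
\cM^\opL_{\cR,\delta}f\lesssim S_*f,\qquad \|\cM^\opL_{\cR,\delta}f\|_2\lesssim\log(2+\#\cR)\,\|f\|_2 .
\end{equation}
The second estimate follows from the Rademacher--Menshov inequality \cite{KS}.

\section{Reduction to test sequences}\label{s:red}

\begin{dfn}
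A \emph{test sequence} for $\opL$ is a sequence of tuples $(H,h,\cR,\delta,A,E)$, where $H$ is a model of $\opL$ on some $L^2(Y)$, $h\in L^2(Y)$ and $E\subseteq Y$, such that $A\to\infty$ and, uniformly along the sequence,
\[
\|h\|_\infty\leq1,\qquad \cM^H_{\cR,\delta}h\geq A\text{ on }E,\qquad |E|\gtrsim\|h\|_2^2>0,\qquad\log\#\cR\lesssim A^2 .
\]
It is \emph{extremal} if $\log\Lambda(\cR,\delta)\lesssim A$. It is \emph{localised in $(\Sigma_0,\Sigma_1)$}, for compact sets $\Sigma_0,\Sigma_1\subseteq G$, if in every term $H=\opL$, $\supp h\subseteq\Sigma_0$ and $E\subseteq\Sigma_1$.
\end{dfn}

If a homomorphism $G\to G'$ maps $\opL$ to a sub-Laplacian $\opL'$, then models of $\opL'$ are models of $\opL$. Thus \emph{test sequences lift from quotients}.

The first step is a transference argument of the kind found in \cite{CW}.

\begin{lem}\label{lem:transfer}
If $\opL$ has an (extremal) test sequence, then it has an (extremal) test sequence localised in $(\overline{B_2},\overline{B_1})$.
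\end{lem}
\begin{proof}
Consider one term, with $|E|\geq c\|h\|_2^2$, and let $K_R$ be the kernel of $\Psi((\opL-R)/\delta)$. By \eqref{eq:hul}, if $\rho=\Lambda^C$ for a large constant $C$, then $\sum_{R\in\cR}\int_{|x|\geq\rho}|K_R|\leq1$.

For $y\in Y$ set $f_y(x)=\mathbf 1_{B_{2\rho}}(x)(\pi(x)h)(y)$, and fix $x\in B_\rho$. By \eqref{eq:calculus},
\[
\bigl|f_y*K_R(x)-\bigl(\pi(x)\Psi(\tfrac{H-R}\delta)h\bigr)(y)\bigr|\leq\int_{|x'|\geq\rho}|(\pi(xx'^{-1})h)(y)|\,|K_R(x')|\,dx'.
\]
The sum over $R$ of the right-hand sides has norm at most $\|h\|_2$ in $L^2(dy)$, so it exceeds $A/2$ on a set of measure at most $4A^{-2}\|h\|_2^2$. Moreover $\max_R|\pi(x)\Psi(\frac{H-R}\delta)h|$ is equimeasurable with $\cM^Hh$. Hence, for large $A$, the set of $y$ with $\cM^\opL f_y(x)\geq A/2$ has measure at least $c\|h\|_2^2/2$. Integration over $x\in B_\rho$ gives
\[
\int_Y|\{x\in B_\rho:\cM^\opL f_y(x)\geq A/2\}|\,dy\geq\frac c2|B_\rho|\,\|h\|_2^2=2^{-Q-1}c\int_Y\|f_y\|_2^2\,dy .
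\]
So the corresponding inequality between the integrands holds for some $y$ with $f_y\neq0$. The function $f_y\circ D_\rho$, with parameters $\rho^2\cR$, $\rho^2\delta$ and $A/2$, gives the required term.
\end{proof}

Next we use random translates, following Stein \cite{St}, together with a truncation. We shall use twice the fact that, if $t$ is uniformly distributed in $[-1,1]$ and $a,b\in\CC$, then
\begin{equation}\label{eq:smallball}
\PP(|ta+b|\leq s)\leq s/|a| .
\end{equation}

\begin{prop}\label{prp:spread}
Suppose that $\opL$ has a test sequence localised in $(\Sigma_0,\Sigma_1)$. Let $\Omega$ be compact, and let $U$ be a bounded open set containing $\Omega\Sigma_1^{-1}\Sigma_0$. Then, for every $\eta>0$, there are $g\in C_c(U)$, $\cR$ and $\delta$ such that
\[
\|g\|_\infty\leq\eta,\qquad|\{x\in\Omega:\cM^\opL_{\cR,\delta}g(x)<1/\eta\}|\leq\eta .
\]
If the sequence is extremal, we may also require that $\|w(\opL)g\|_2\leq\eta$.
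\end{prop}
\begin{proof}
Choose a compact neighbourhood $\Gamma$ of $\Omega\Sigma_1^{-1}$ with $\Gamma\Sigma_0\subseteq U$, and let $T\geq1$. Implicit constants will not depend on $T$, and $o(1)$ refers to the limit along the sequence with $T$ fixed. Given a term of the sequence, let $n=\lceil T/|E|\rceil$, so that $n\|h\|_2^2\lesssim T$. Set
\[
g_1(x)=\sum_{i=1}^nt_i\,h(\gamma_i^{-1}x),
\]
where the $t_i\in[-1,1]$ and $\gamma_i\in\Gamma$ are independent and uniformly distributed. Then $\supp g_1\subseteq\Gamma\Sigma_0$ and $\EE\|g_1\|_2^2\lesssim T$.

For $x\in\Omega$, each event $\gamma_i^{-1}x\in E$ has probability $|E|/|\Gamma|$. When one of them occurs we apply \eqref{eq:smallball} to the corresponding $t_i$. This gives
\[
\PP(\cM g_1(x)<2A/T)\leq e^{-T/|\Gamma|}+2/T\lesssim1/T .
\]
Further, $e^s\leq1+s+s^2$ for $|s|\leq1$. Thus, for all $x\in G$ and $\omega\in\{\pm1,\pm i\}$,
\[
\EE\,e^{\Re(\omega g_1(x))}\leq(1+\|h\|_2^2/|\Gamma|)^n\leq e^{CT},
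\]
and so $\EE\,e^{|g_1(x)|/2}\leq4e^{CT}$. Let $g_2=g_1\mathbf 1_{\{|g_1|\leq\sqrt A\}}$. By Markov's inequality, we can fix the $t_i$ and $\gamma_i$ so that
\[
\|g_1\|_2^2\lesssim T,\quad|\{x\in\Omega:\cM g_1(x)<2A/T\}|\lesssim1/T,\quad\|g_1-g_2\|_2^2\lesssim e^{CT-\sqrt A/4}.
\]
Since $\log\#\cR\lesssim A^2$, it follows from \eqref{eq:RM} that $\|\cM(g_1-g_2)\|_2=o(1)$.

Now let $\epsilon=1/(A\Lambda)$ and $g_3=\Phi(\epsilon\sqrt\opL)g_2$. For large $A$ we have $g_3\in C_c(U)$ and $\|g_3\|_\infty\lesssim\sqrt A$. For $s\geq0$,
\[
|\Psi((s-R)/\delta)|\,|1-\Phi(\epsilon\sqrt s)|\lesssim\epsilon^2(R+\delta),
\]
whence $\|\cM(g_2-g_3)\|_2\lesssim\epsilon^2\Lambda^2\sqrt T=o(1)$.

The function $g=T^2A^{-1}g_3$ therefore satisfies $\|g\|_\infty=o(1)$, and $\cM g\geq T$ on $\Omega$ outside a set of measure $O(1/T)+o(1)$. In the extremal case $\log(1/\epsilon)\lesssim A$, and
\[
\|w(\opL)g\|_2\lesssim T^{5/2}A^{-1}\sup_{s\geq0}|w(s)\Phi(\epsilon\sqrt s)|=T^{5/2}A^{-1}\,o(\log(1/\epsilon))=o(1).
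\]
It remains to take $T$ large, and then a sufficiently late term of the sequence.
\end{proof}

\begin{lem}\label{lem:random}
Suppose that $f_t=\sum_it_ig_i$ converges in $L^2$ for all $t\in[-1,1]^\NN$, and that $\sup_iS_*g_i=\infty$ almost everywhere on a measurable set $\Omega$. Then, for almost every $t$, $S_*f_t=\infty$ almost everywhere on $\Omega$.
\end{lem}
\begin{proof}
By \eqref{eq:smallball}, $\PP(S_*f_t(x)\leq s)\leq s/|S_Rg_i(x)|$ for all $i$, $R$ and $s$. Hence this probability vanishes for almost all $x\in\Omega$, and Fubini's theorem applies.
\end{proof}

\begin{cor}\label{cor:div}
Under the assumptions of Proposition \ref{prp:spread}, there is a continuous $f$, vanishing outside $U$, with $S_*f=\infty$ almost everywhere on $\Omega$. Every sub-Laplacian with a test sequence has the divergence property. If the sequence is extremal, all the functions may be chosen with $w(\opL)f\in L^2(G)$.
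\end{cor}
\begin{proof}
For the first assertion, apply Lemma \ref{lem:random} to the functions given by Proposition \ref{prp:spread} with $\eta=2^{-i}$. In view of Lemma \ref{lem:transfer}, any test sequence thus yields $f_i\in C_c(G)$ with $S_*f_i=\infty$ almost everywhere on $B_i$. Multiply the $f_i$ by positive constants so that their $L^1$ and $L^\infty$ norms, and in the extremal case the norms $\|w(\opL)f_i\|_2$, are summable. Then apply Lemma \ref{lem:random} once more.
\end{proof}

\section{Divergence on $2$-step groups}\label{s:two}

Let $G=\lie g_1\times\lie g_2$ be a $2$-step group with sub-Laplacian $\opL$. For $\mu\in\lie g_2^*$, define the skew-symmetric operator $J_\mu$ on $\lie g_1$ by $\langle J_\mu z,z'\rangle=\mu([z,z'])$. The condition $J_\mu^2=-|\mu|^2$ characterises H-type groups with their distinguished sub-Laplacians. We regard $iJ_\mu$ as a Hermitian operator on $\lie g_1\otimes\CC$.

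\begin{thm}\label{thm:criterion}
Let $\mu_0,\nu_1,\nu_2\in\lie g_2^*$.
\begin{enumerate}[label=(\alph*)]
\item Suppose that $J_{\mu_0}$ is invertible, and let $\Pi$ be the eigenprojection of $iJ_{\mu_0}$ for an eigenvalue $b_0>0$. If $\Pi J_{\nu_1}\Pi$ and $\Pi J_{\nu_2}\Pi$ do not commute, then $\opL$ has a test sequence.
\item If $J_{\nu_1}$ is invertible and does not commute with $J_{\nu_2}$, then $\opL-\partial_t^2$ on $G\times\RR$ has a test sequence.
\end{enumerate}
\end{thm}

We prove this after some preparation.

\subsection{Landau levels and matrix pencils}
Given $\mu_0,\nu_1,\nu_2$, a monomial representation of $G$ on $L^2(\lie g_1\times\TT^2)$ is defined by
\begin{equation}\label{eq:rep}
(\pi(z',u')h)(z,\theta)=e^{i\mu_0(u)}h\bigl(z+z',\theta+(\nu_1(u),\nu_2(u))\bigr),\qquad u=u'+\tfrac12[z,z'].
\end{equation}
On functions $\varphi(z)e^{i\eta\cdot\theta}$, $\eta\in\ZZ^2$, the corresponding model acts as $H_{\mu_0+\eta_1\nu_1+\eta_2\nu_2}$, where
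\[
H_\mu=-\nabla_\mu\cdot\nabla_\mu=-\sum_j\partial_{z_j}^2-iJ_\mu z\cdot\nabla+\tfrac14|J_\mu z|^2,\qquad\nabla_\mu=\nabla+\tfrac i2J_\mu z .
\]
Suppose that $J_\mu$ is invertible, and let $b_1,\dots,b_m$ be the positive eigenvalues of $iJ_\mu$. The spectrum of $H_\mu$ consists of the eigenvalues $\sum_j(2\alpha_j+1)b_j$, with integers $\alpha_j\geq0$. The Gaussian $\exp(-\langle|J_\mu|z,z\rangle/4)$ is an eigenfunction with eigenvalue $\frac12\tr|J_\mu|$. If $iJ_\mu v=bv$ with $b>0$, then differentiation shows that
\begin{equation}\label{eq:excited}
\varphi_{\mu,v}(z)=(v\cdot z)\,e^{-\langle|J_\mu|z,z\rangle/4}\quad\text{has eigenvalue}\quad\tfrac12\tr|J_\mu|+2b;
\end{equation}
here the dot product is bilinear.

By Rellich's theorem \cite[Chapter II, \S6]{Kato}, a Hermitian pencil $P_1+tP_2$ has an orthonormal eigenbasis $v_j(t)$ and eigenvalues $\beta_j(t)$ that are real-analytic in $t\in\RR$. \emph{If $P_1$ and $P_2$ do not commute, then some $\beta_j$ is not affine} \cite{MT}. Indeed, otherwise comparison of the coefficients of $t^2$ in $\tr(P_1+tP_2)^2$ gives $\tr P_2^2=\sum_j\beta_j'(0)^2=\sum_j\langle P_2v_j(0),v_j(0)\rangle^2$, and so $P_2$ is diagonal in the basis $v_j(0)$.

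For a function $e$, analytic near $0$ and with $e''(0)\neq0$, we set
\begin{equation}\label{eq:q}
q(\eta)=\eta_1e(\eta_2/\eta_1)-e(0)\eta_1-e'(0)\eta_2
\end{equation}
when $\eta_1>0$ and $\eta_2/\eta_1$ is small. Let $r$ have the sign of $e''(0)$, and let $\eta^s=(\lfloor e''(0)s^2/(2r)\rfloor,s)$ for $s\in\NN$. Then $\eta_2^s/\eta_1^s\to0$ and, by Taylor's formula,
\begin{equation}\label{eq:thick}
\lim_{s\to\infty}q(\eta^s+\kappa)=r\qquad\text{for every }\kappa\in\ZZ^2 .
\end{equation}
Finally, the function $(\cos)_+$ has mean $1/\pi$ and an absolutely convergent Fourier series. By the Riemann--Lebesgue lemma, for measurable $E\subseteq\TT^2$,
\begin{equation}\label{eq:RL}
\int_E(\cos(\eta\cdot\theta+\alpha))_+\,d\theta\to|E|/\pi\quad\text{as }|\eta|\to\infty,\text{ uniformly in }\alpha\in\RR .
\end{equation}

\subsection{A tree of functions}
The following lemma adapts the construction in \cite{Kar}; a stopping rule keeps the full sum bounded.

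\begin{lem}\label{lem:tree}
Let $Y_0\subseteq Y$ have measure $1$, and let $c>0$, $k\in\NN$ and $N=2^k-1$. Let $V_1,\dots,V_N$ be mutually orthogonal subspaces of $L^2(Y)$. Assume that, for all $n$, all measurable $E\subseteq Y_0$ and all $\epsilon>0$, there is $p$ such that
\begin{equation}\label{eq:treehyp}
|p|\leq\mathbf 1_E,\qquad\int(\Re p)_+\geq c|E|,\qquad\dist(p,V_n)<\epsilon .
\end{equation}
Then, for all $\epsilon>0$, there are $p_1,\dots,p_N$ with $|p_n|\leq\mathbf 1_{Y_0}$ and $\dist(p_n,V_n)<\epsilon$, such that
\[
|p_1+\dots+p_N|\leq3\sqrt k,\qquad\bigl|\{\max_n|p_1+\dots+p_n|\geq ck/4\}\bigr|\geq c/4 .
\]
\end{lem}
\begin{proof}
Identify $1,\dots,N$ with the words $v$ in the letters $\pm1$ of length less than $k$, ordered by the value of $\sum_iv_i2^{-i}$. The words beginning with $v-$ precede $v$, and those beginning with $v+$ follow $v$.

Set $E_\emptyset=Y_0$. Given $E_v$, choose $p_v$ satisfying \eqref{eq:treehyp} for $E_v$ and $V_v$. Let $P_v$ be the sum of the $p_{v'}$ over the prefixes $v'$ of $v$, including $v$. Split $\{y\in E_v:|P_v(y)|\leq2\sqrt k\}$ into the part $E_{v+}$ where $\Re p_v>0$ and the remaining part $E_{v-}$.

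For $y\in Y_0$, the words $v$ of length less than $k$ with $y\in E_v$ are the prefixes of one such word $v(y)$. So $P=\sum_vp_v$ satisfies $|P(y)|=|P_{v(y)}(y)|\leq2\sqrt k+1$. Sets indexed by words of equal length are disjoint, whence $\sum_v\|p_v\|_2^2\leq k$. By orthogonality of the $V_v$, $\|P\|_2^2\leq2k$ if $\epsilon$ is small, as we may assume.

The word $v(y)$ has length $k-1$ unless $|P(y)|>2\sqrt k$, and the latter happens on a set of measure at most $1/2$. Therefore $\sum_v|E_v|\geq k/2$. The function $Z=\sum_v(\Re p_v)_+$ thus satisfies $0\leq Z\leq k$ and $\int Z\geq ck/2$, so $Z\geq ck/4$ on a set of measure at least $c/4$.

Finally, a proper prefix $v$ of $v(y)$ precedes $v(y)$ if and only if $\Re p_v(y)>0$. Hence $Z(y)$ is the real part of the partial sum ending either at $v(y)$ or just before it.
\end{proof}

We shall use this as follows. Let $I_1,\dots,I_N$ be bounded open intervals in $(0,\infty)$, in increasing order and with disjoint closures. Suppose that each $h_n$ is within $O(\epsilon)$ of the range of $\mathbf 1_{I_n}(H)$. Let $\cR$ consist of one point slightly to the right of each $I_n$. By the spectral theorem, for small $\delta$,
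\begin{equation}\label{eq:order}
\bigl\|\cM^H_{\cR,\delta}(h_1+\dots+h_N)-\max_n|h_1+\dots+h_n|\bigr\|_2\lesssim N^2\epsilon .
\end{equation}
Take $h_n=p_n/(3\sqrt k)$, possibly tensored with a fixed nonzero $L^2$ function bounded by $1$, and take $\epsilon$ small in terms of $k$. We obtain a term of a test sequence with
\[
A\simeq\sqrt k,\qquad\#\cR<2^k,\qquad\|h\|_2\lesssim1\lesssim|E| .
\]

\subsection{Crossing of Landau levels}
\begin{proof}[Proof of Theorem \ref{thm:criterion}(a)]
The pencil $\Pi iJ_{\nu_1+t\nu_2}\Pi$ on the range of $\Pi$ has an analytic unit eigenvector $v(t)$ whose eigenvalue $\beta(t)$ is not affine. By adding a multiple of $\nu_2$ to $\nu_1$, we may assume that $\beta''(0)\neq0$. Let $\ell$ be the differential at $\mu_0$ of $\mu\mapsto\frac12\tr|J_\mu|$, which is smooth there. Set
\[
e_0=\tfrac12\tr|J_{\mu_0}|+2b_0,\qquad e(t)=\ell(\nu_1+t\nu_2)+2\beta(t).
\]
Replacing $\nu_j$ with $\nu_j-s_j\mu_0$ leaves $v(t)$ unchanged and subtracts $(s_1+ts_2)e_0$ from $e(t)$. So we may also assume that $e(0)=e'(0)=0$. Define $q$ by \eqref{eq:q}.

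Fix $k$ and $\epsilon$. Choose bounded open intervals $I_1,\dots,I_N$, in increasing order and with disjoint closures, in the half-line $e''(0)\cdot(0,\infty)$. Let $V_n\subseteq L^2(\TT^2)$ be the linear span of the $e^{i\eta\cdot\theta}$ with
\[
\eta_1>0,\qquad q(\eta)\in I_n,\qquad|v(\eta_2/\eta_1)-v(0)|<\epsilon .
\]
Then \eqref{eq:treehyp} holds with $c=1/4$ and $p=\mathbf 1_Ee^{i\eta^s\cdot\theta}$, where $r\in I_n$ and $s$ is large. To see this, use \eqref{eq:RL}, approximate $\mathbf 1_E$ by a trigonometric polynomial, and use \eqref{eq:thick}.

Let $p_n$ be given by Lemma \ref{lem:tree}. By orthogonality in $\theta$, the function $\varphi_{\mu_0,v(0)}\otimes p_n$ is within $O(\epsilon)$ of a finite linear combination of the functions
\begin{equation}\label{eq:pieces}
\varphi_{\mu_0,v(\eta_2/\eta_1)}(z)\,e^{i\eta\cdot\theta},\qquad q(\eta)\in I_n .
\end{equation}

Fix one of these finitely many $\eta$, and let $\nu=\eta_1\nu_1+\eta_2\nu_2$. Take an analytic orthonormal eigenbasis $u_j(\sigma)$ of $iJ_{\mu_0+\sigma\nu}$, with eigenvalues $a_j(\sigma)$. Differentiating the eigenvalue equation shows that the $u_j(0)$ with $a_j(0)=b_0$ form an eigenbasis of $\Pi iJ_\nu\Pi$ on the range of $\Pi$, with eigenvalues $a_j'(0)$. Hence $v(\eta_2/\eta_1)$ is a combination of those $u_j(0)$ for which $a_j(0)=b_0$ and $a_j'(0)=\eta_1\beta(\eta_2/\eta_1)$. By \eqref{eq:excited}, $\varphi_{\mu_0,v(\eta_2/\eta_1)}$ is then the $L^2$ limit, as $\sigma\to0^+$, of combinations of eigenfunctions of $H_{\mu_0+\sigma\nu}$ with eigenvalues
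\[
e_0+\sigma\ell(\nu)+2\sigma\eta_1\beta(\eta_2/\eta_1)+O(\sigma^2)=e_0+\sigma q(\eta)+O(\sigma^2).
\]

Let $H$ be the model given by \eqref{eq:rep} for the triple $(\mu_0,\sigma\nu_1,\sigma\nu_2)$. For small $\sigma>0$, it follows that each $\varphi_{\mu_0,v(0)}\otimes p_n$ is within $O(\epsilon)$ of the range of $\mathbf 1_{e_0+\sigma I_n}(H)$. We conclude by \eqref{eq:order}.
\end{proof}

\subsection{An additional Euclidean variable}
\begin{proof}[Proof of Theorem \ref{thm:criterion}(b)]
For small $t$, let $b_1(t),\dots,b_m(t)$ be the positive analytic eigenvalues of $iJ_{\nu_1+t\nu_2}$. The other eigenvalues are their negatives, so some $b_{j_0}$ is not affine. Hence one of $\sum_jb_j$ and $\sum_jb_j+2b_{j_0}$ is not affine; call it $e$.

Outside a countable set of $t$ we have $e''(t)\neq0$, and every function $\sum_j(2\alpha_j+1)b_j$ that agrees with $e$ at $t$ is identical to $e$. By changing $\nu_1$, we may assume that this is so at $t=0$. Then, for small $t$, the eigenvalue $e(t)$ of $H_{\nu_1+t\nu_2}$ is uniformly separated from the rest of the spectrum.

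Write $H_\eta$ and $\nabla_\eta$ for the operators corresponding to $\eta_1\nu_1+\eta_2\nu_2$. By scaling, if $\eta_1>0$ and $\eta_2/\eta_1$ is small, then $\lambda_\eta=\eta_1e(\eta_2/\eta_1)$ is an eigenvalue of $H_\eta$ at distance $\gtrsim\eta_1$ from the rest of the spectrum. Let $W_\eta$ be its eigenspace. Define $q$ by \eqref{eq:q}, choose the $I_n$ as in the previous proof, and let $V_n$ be the linear span of the spaces $W_\eta\otimes e^{i\eta\cdot\theta}$ with $q(\eta)\in I_n$. We verify \eqref{eq:treehyp} for $Y_0=[0,1]^{2m}\times\TT^2$.

The Gaussian or \eqref{eq:excited} provides an eigenfunction $\varphi_t$ for $e(t)$ that depends continuously on $t$ in the Schwartz topology. For $\mu=\nu_1+t\nu_2$, the twisted translations $\varphi\mapsto e^{-i\langle J_\mu a,z\rangle/2}\varphi(z-a)$ commute with $\nabla_\mu$. Sum the twisted translates of $\varphi_t$ over a fixed, sufficiently sparse lattice, and multiply by a constant. For small $t$ we obtain smooth functions $\Theta_t$ with
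\[
H_\mu\Theta_t=e(t)\Theta_t,\qquad|\Theta_t|\leq1,\qquad|\nabla_\mu\Theta_t|\lesssim1,
\]
and $|\Theta_t|\gtrsim1$ on a fixed nonempty periodic open set. For $\eta=\eta^s$, with $r\in I_n$, put
\[
\Theta^\eta(z)=\Theta_{\eta_2/\eta_1}(\sqrt{\eta_1}\,z),\qquad p=\mathbf 1_E\,\Theta^\eta(z)\,e^{i\eta\cdot\theta}.
\]
If $E$ is the product of a box and a subset of $\TT^2$, then \eqref{eq:RL} gives $\liminf_{s\to\infty}\int(\Re p)_+\geq2c|E|$ for a fixed $c>0$. Since $|\Theta^\eta|\leq1$, this extends by additivity and approximation to all measurable $E\subseteq Y_0$.

Next approximate $\mathbf 1_E$ in $L^2$ by a finite sum $\sum_\kappa a_\kappa(z)e^{i\kappa\cdot\theta}$ with $a_\kappa\in C_c^\infty(\lie g_1)$. For fixed $\kappa$, the operator $\nabla_{\eta+\kappa}-\nabla_\eta$ is multiplication by a fixed linear function, and $\lambda_{\eta+\kappa}-\lambda_\eta=O(1)$. Since $H_\eta\Theta^\eta=\lambda_\eta\Theta^\eta$ and $|\nabla_\eta\Theta^\eta|\lesssim\eta_1^{1/2}$, the Leibniz rule gives
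\[
\|(H_{\eta+\kappa}-\lambda_{\eta+\kappa})(a_\kappa\Theta^\eta)\|_2=O(\eta_1^{1/2}).
\]
By the spectral gap, $\dist(a_\kappa\Theta^\eta,W_{\eta+\kappa})=O(\eta_1^{-1/2})$. Together with \eqref{eq:thick}, this shows that $\dist(p,V_n)\to0$ as $s\to\infty$, and \eqref{eq:treehyp} is proved.

Lemma \ref{lem:tree} now gives functions $p_n$, each within $\epsilon$ of an element of $V_n$. These elements involve only finitely many $\eta$. Take the representation \eqref{eq:rep} with $\mu_0=0$, and extend it to $G\times\RR$ by letting $t\in\RR$ act as
\[
h(z,\theta)\mapsto e^{i\tau t}h\bigl(z,\theta-t\omega/(2\tau)\bigr),\qquad\omega=(e(0),e'(0)).
\]
The resulting model $H$ of $\opL-\partial_t^2$ acts on $W_\eta\otimes e^{i\eta\cdot\theta}$ as the scalar
\[
\lambda_\eta+\Bigl(\tau-\frac{\omega\cdot\eta}{2\tau}\Bigr)^2=\tau^2+q(\eta)+\frac{(\omega\cdot\eta)^2}{4\tau^2}.
\]
For large $\tau$, each $p_n$ is therefore within $\epsilon$ of the range of $\mathbf 1_{\tau^2+I_n}(H)$. We conclude by \eqref{eq:order}.
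\end{proof}

\subsection{H-type and free groups}
\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:div}, it is enough to find test sequences. On an H-type group, orthonormal elements of $\lie g_2^*$ give anticommuting complex structures. So (ii) follows from Theorem \ref{thm:criterion}(b).

For (i), take three such structures $J_1,J_2,J_3$. Their product is a symmetric involution commuting with each of them. After changing the sign of $J_3$ if necessary, there is a unit vector $X_1$ with $J_1J_2J_3X_1=-X_1$. Complete $X_1$, $X_2=J_1X_1$, $X_3=J_2X_1$, $X_4=J_3X_1$ to an orthonormal basis. The span $V$ of these four vectors is a copy of the quaternions, on which $J_1,J_2,J_3$ act as left multiplication by $\mathbf i,\mathbf j,\mathbf k$.

Let $T=\diag(a,a^{-1},1,\dots,1)$. In the basis $TX_j$, which is orthonormal for the sub-Laplacian in (i), the matrices $J_l$ are replaced by $TJ_lT$. We have $TJ_1T=J_1$, and $TJ_lT=J_l$ on $V^\perp$. Evaluation on $1,\mathbf i,\mathbf j,\mathbf k$ shows that, on $V$,
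\[
TJ_lT=\tfrac12(a+a^{-1})J_l+\tfrac12(a-a^{-1})C_l\qquad(l=2,3),
\]
where $C_2,C_3$ are right multiplication by $\mathbf j,\mathbf k$. Extend $C_2,C_3$ by zero on $V^\perp$. They commute with the eigenprojection $\Pi=(1+iJ_1)/2$, whereas $\Pi J_2\Pi=\Pi J_3\Pi=0$. Therefore
\[
[\Pi TJ_2T\Pi,\Pi TJ_3T\Pi]=\tfrac14(a-a^{-1})^2\,\Pi[C_2,C_3].
\]
This is nonzero, since the real part of $\Pi[C_2,C_3]$ is $\frac12[C_2,C_3]\neq0$. So Theorem \ref{thm:criterion}(a) applies.

Case (i) includes the quaternionic Heisenberg group, whose first layer has dimension $4$. In case (iii), the basis defining $\opL$ generates the Lie algebra freely. Map four of its elements to $aX_1,a^{-1}X_2,X_3,X_4$ and the others to $0$, and lift the test sequence.
\end{proof}

\section{Sharpness of the logarithm}\label{s:three}

By Corollary \ref{cor:div}, Theorem \ref{thm:sharp} will follow once we construct an extremal test sequence. Let $N$ be a large integer, and set $\epsilon=N^{-1}$ and $\delta=N^{-8}$.

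\subsection{The model}
Use coordinates $(y,z)\in\RR\times\RR^3$, and let
\[
P(\xi)=\begin{pmatrix}1&0&\epsilon\\0&1&-\xi\\\epsilon&-\xi&1\end{pmatrix}.
\]
The operators $\partial_{z_j}$, $z_j\partial_y$, $iy$ (of degree $1$), $\partial_y$, $iz_j$ (of degree $2$) and $i$ (of degree $3$) span a graded Lie algebra of step $3$. It is the Lie algebra of the group of unitary operators
\[
h\mapsto e^{i(a+by+c\cdot z)}\,h(y+a'+c'\cdot z,\,z+c'').
\]
Since $G$ is free nilpotent of step at least $3$, it has a monomial representation with
\[
d\pi(X_j)=\partial_{z_j},\quad d\pi(X_{3+j})=i(P(-i\partial_y)z)_j\quad(j=1,2,3),\quad d\pi(X_7)=i(1+\delta y/2),
\]
and $d\pi(X_j)=0$ for $j>7$. The corresponding model is
\[
H=H_0+(1+\delta y/2)^2,
\]
where, after a Fourier transform in $y$, $H_0$ becomes the family of harmonic oscillators $H_0(\xi)=-\sum_j\partial_{z_j}^2+|P(\xi)z|^2$.

Let $|\xi|\leq1/4$ and $\rho=(\xi^2+\epsilon^2)^{1/2}$, so that $\epsilon\leq\rho\leq1/3$. The matrix $P(\xi)$ has eigenvalues $1$ and $1\pm\rho$, with unit eigenvectors
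\[
(\xi,\epsilon,0)/\rho,\qquad(\epsilon,-\xi,\pm\rho)/(\sqrt2\rho).
\]
Hence $H_0(\xi)$ has the eigenvalues
\[
3+2\bigl(\alpha_1+(1+\rho)\alpha_2+(1-\rho)\alpha_3\bigr),
\]
with integers $\alpha_j\geq0$. The eigenvalue $5$ is simple, and lies at distance at least $2\rho$ from the others. Its normalised eigenfunction is
\begin{equation}\label{eq:dark}
\varphi_\xi(z)=c_0(1-\rho^2)^{1/4}\,\frac{\xi z_1+\epsilon z_2}{\rho}\,e^{-\langle P(\xi)z,z\rangle/2},\qquad c_0=\sqrt2\,\pi^{-3/4}.
\end{equation}
Note that $\varphi_\xi$ essentially changes sign as $\xi$ crosses a neighbourhood of $0$ of size $\epsilon$.

\subsection{The adiabatic approximation}
Let $g$ be a Schwartz function with $\supp\hat g\subseteq(-1/4,1/4)$. For a smooth family $\psi=(\psi_\xi)$ of Schwartz functions on $\RR^3$, put
\[
U_\psi g(y,z)=\frac1{2\pi}\int e^{iy\xi}\,\hat g(\xi)\,\psi_\xi(z)\,d\xi .
\]
Then $U_\varphi$ is an isometry, $\|U_\psi g\|_2\leq\|g\|_2\sup_\xi\|\psi_\xi\|_2$, and
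\begin{equation}\label{eq:comm}
yU_\psi g=U_\psi(yg)+iU_{\partial_\xi\psi}\,g .
\end{equation}
Fix a real Schwartz function $g_0$ with $g_0\geq1$ on $[0,1]$ and $\supp\hat g_0\subseteq[-1,1]$. From now on,
\[
g(y)=g_0(y/N),\qquad g_n(y)=\Psi(y-n)\,g(y)\quad(n=1,\dots,N).
\]
The next lemma uses the first-order correction familiar from the adiabatic theorem \cite{Kato50}.

\begin{lem}\label{lem:adiabatic}
Let $T=(H-6)/\delta$. Then $\|\Psi(T-n)U_\varphi g-U_\varphi g_n\|_2\lesssim N^{-3/2}$.
\end{lem}
\begin{proof}
Let $B=B(\xi)$ be the matrix whose rows are the above eigenvectors of $P(\xi)$, multiplied by the square roots of the eigenvalues. The normalised eigenfunctions of $H_0(\xi)$ are $h_{\alpha,\xi}(z)=|\det B|^{1/2}h_\alpha(Bz)$, where the $h_\alpha$ are the Hermite functions. By the recurrence relations for the $h_\alpha$, the derivative $\partial_\xi h_{\alpha,\xi}$ is a combination of the $h_{\beta,\xi}$ with $|\beta-\alpha|\leq2$. The coefficients are linear in the entries of $B'B^{-1}$, so their $j$th derivatives are $O_{\alpha,j}(\epsilon^{-j-1})$.

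Since $\varphi_\xi$ is real and normalised, $\partial_\xi\varphi_\xi\perp\varphi_\xi$. We may thus solve
\[
(H_0(\xi)-5)\chi_\xi=i\partial_\xi\varphi_\xi
\]
by dividing each of these finitely many coefficients by the corresponding difference of eigenvalues. The reciprocals of the differences also have $j$th derivatives $O(\epsilon^{-j-1})$. Hence
\[
\|\partial_\xi^j\varphi_\xi\|_2\lesssim_j\epsilon^{-j},\qquad\|\partial_\xi^j\chi_\xi\|_2\lesssim_j\epsilon^{-j-2}.
\]

Let $\psi=\varphi-\delta\chi$ and $u=e^{isy}g$, where $|s|\leq1/10$. Note that $T=\delta^{-1}(H_0-5)+y+\delta y^2/4$. By \eqref{eq:comm} and the choice of $\chi$,
\[
TU_\psi u-U_\psi(yu)=-i\delta U_{\partial_\xi\chi}u+\tfrac14\delta y^2U_\psi u .
\]
Again by \eqref{eq:comm}, the right-hand side has norm $\lesssim\delta\epsilon^{-4}\|(1+y^2)g\|_2\lesssim N^{-3/2}$. Differentiating $e^{i(t-s)T}U_\psi(e^{isy}g)$ in $s$, we deduce that
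\[
\|e^{itT}U_\psi g-U_\psi(e^{ity}g)\|_2\lesssim|t|N^{-3/2}\qquad(|t|\leq1/10).
\]
Now use the identity
\[
\Psi(x-n)=\Psi(0)+\frac1{2\pi}\int_{-1/10}^{1/10}\widehat{\Psi'}(t)\,\frac{e^{it(x-n)}-1}{it}\,dt
\]
with $x=T$ and with $x=y$. This proves the lemma with $U_\psi$ in place of $U_\varphi$. Passing from $U_\psi$ to $U_\varphi$ costs only $O(\delta\epsilon^{-2}\|g\|_2)$.
\end{proof}

\subsection{The lower bound}
\begin{lem}\label{lem:hilbert}
Let $\varphi^0(z)=c_0z_1e^{-|z|^2/2}$. If $|y-n|\leq1$ and $z\in[1,2]^3$, then
\[
U_\varphi g_n(y,z)=\frac i\pi\,g(n)\,\varphi^0(z)\log N+O(1).
\]
\end{lem}
\begin{proof}
Since $\|g'\|_\infty+\|g''\|_1\lesssim1/N$, we have $\|g_n''-g(n)\Psi''(\cdot-n)\|_1\lesssim1/N$. Take Fourier transforms, and recall that $\widehat{\Psi'}(0)=-1$. For $1/N\leq|\xi|\leq1/4$ we get
\[
e^{iy\xi}\hat g_n(\xi)=\frac{ig(n)}\xi+O\Bigl(1+\frac1{N\xi^2}\Bigr).
\]
In the same range, by \eqref{eq:dark},
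\[
\varphi_\xi(z)=\operatorname{sgn}(\xi)\,\varphi^0(z)+O\Bigl(|\xi|+\frac1{N|\xi|}\Bigr).
\]
The product is $ig(n)\varphi^0(z)/|\xi|+O(1+N^{-1}\xi^{-2})$, and its integral gives the stated expression. The range $|\xi|<1/N$ contributes $O(1)$, because $|\hat g_n|\lesssim N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We have $\|U_\varphi g\|_\infty\lesssim\|\hat g\|_1\lesssim1$ and $\|U_\varphi g\|_2^2\simeq N$. Let $\cR=\{6+n\delta:1\leq n\leq N\}$. By Lemma \ref{lem:adiabatic}, $\cM^H_{\cR,\delta}U_\varphi g$ differs from $\max_n|U_\varphi g_n|$ by $O(N^{-1/2})$ in $L^2$. By Lemma \ref{lem:hilbert}, it is therefore $\gtrsim\log N$ on a subset of $[0,N]\times[1,2]^3$ of measure at least $N/2$. As $\Lambda(\cR,\delta)\lesssim N^8$, a fixed multiple of $U_\varphi g$ gives an extremal test sequence with $A\simeq\log N$.
\end{proof}

\section{Failure of localisation}\label{s:loc}

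We multiply a group from Theorem \ref{thm:main} by a group on which waves can travel many times around a circle of unit radius. This carries the divergence from one side of the circle to the other.

Let $G_1=\CC^2\times\RR^2$ be the $2$-step group with
\[
J_\mu(z_1,z_2)=i(\mu_1z_1+\mu_2z_2,\ \mu_2z_1),
\]
and let $\opL_1$ be its sub-Laplacian. It acts on $\varphi(z)e^{i\mu\cdot u}$ as $H_\mu$. For $\mu_1,\mu_2>0$, set
\[
b_\pm=\tfrac12\Bigl(\sqrt{\mu_1^2+4\mu_2^2}\pm\mu_1\Bigr),\qquad\vartheta=\tfrac12\arctan(2\mu_2/\mu_1).
\]
In the coordinates $z_+=z_1\cos\vartheta+z_2\sin\vartheta$ and $z_-=z_2\cos\vartheta-z_1\sin\vartheta$, we have $J_\mu=\diag(ib_+,-ib_-)$. Thus, for integers $l\geq0$, the function
\[
\varphi_{\mu,l}=c_{\mu,l}\,\overline{z_-}^{\,l}\exp\bigl(-(b_+|z_+|^2+b_-|z_-|^2)/4\bigr),
\]
normalised in $L^2$ with $c_{\mu,l}>0$, is an eigenfunction of $H_\mu$ with eigenvalue $b_++(2l+1)b_-$.

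For large $k$, let $\mu^k$ be the point where $b_+=k^4$ and $b_-=2k$, and let $e_k=k^4+2k(2k+1)$. Write $\alpha=\arg z_-$ in the coordinates associated with $\mu^k$. Let $F_k$ be the positive multiple of
\[
\varphi_{\mu^k,k}(z)\,e^{i\mu^k\cdot u}\,\mathbf 1_{[0,1]^2}(u)
\]
with $\|F_k\|_\infty=1$. Then $|F_k|\gtrsim1$ on the set
\[
E_k'=\{|z_+|\leq k^{-2},\ ||z_-|-1|\leq k^{-1/2},\ |\alpha-\pi|\leq1/10,\ u\in[0,1]^2\},
\]
and $|E_k'|\simeq k^{-9/2}\simeq\|F_k\|_2^2$. Since $\vartheta\to0$, the $L^2$ mass of $F_k$ concentrates on $\{z_1=0,\ |z_2|=1\}$.

\begin{lem}\label{lem:ring}
Fix $j\in\ZZ$. As $k\to\infty$, the normalised spectral measure of $e^{-ij\alpha}F_k$ for the operator $k^{-1/2}(\opL_1-e_k)$ converges weakly on $[-\infty,\infty]$ to the unit mass at $-\infty$, $0$ or $+\infty$, according as $j<0$, $j=0$ or $j>0$.
\end{lem}
\begin{proof}
Apart from an arbitrarily small proportion of its $L^2$ mass, the Fourier transform of $e^{-ij\alpha}F_k$ in $u$ is supported where $\mu-\mu^k=O(1)$. In that region
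\[
|\nabla b_+|\lesssim1,\qquad|\nabla b_-|\lesssim k^{-3/2},\qquad|\nabla\vartheta|\lesssim k^{-4}.
\]
So the eigenvalue of $\varphi_{\mu,k+j}$ is $e_k+4kj+O(1)$. The derivatives of $\varphi_{\mu,k+j}$ with respect to $\log b_+$, $\log b_-$ and $\vartheta$ have $L^2$ norms $O(1)$, $O(k)$ and $O(k^2)$. Hence $\|\varphi_{\mu,k+j}-\varphi_{\mu^k,k+j}\|_2\to0$ uniformly in the region. Finally,
\[
\langle\varphi_{\mu^k,k+j},e^{-ij\alpha}\varphi_{\mu^k,k}\rangle=\frac{\Gamma(k+1+j/2)}{\sqrt{k!\,(k+j)!}}\to1 .
\]
The claim follows by Plancherel's theorem in $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Let $\opL_2$ be a sub-Laplacian on a $2$-step group $G_2$ with a test sequence. By Lemma \ref{lem:transfer}, we may take the sequence to be localised. Let $G=G_1\times G_2$ and $\opL=\opL_1+\opL_2$. Fix a nonzero smooth function $\chi(\alpha)=\sum_j\chi_je^{-ij\alpha}$ on the circle, with $0\leq\chi\leq1$ and support in $|\alpha|\leq\pi/4$. Then $\chi_0>0$, and $\chi^-(\alpha)=\sum_{j<0}\chi_je^{-ij\alpha}$ is bounded.

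Fix a term $(\opL_2,h,\cR,\delta,A,E)$, and write $f^{[k]}=f\circ D_{k^{1/4}}$ for functions $f$ on $G_2$. By Lemma \ref{lem:ring} and the joint spectral theorem, for each $R\in\cR$,
\begin{multline*}
\Psi\Bigl(\frac{\opL-e_k-\sqrt kR}{\sqrt k\,\delta}\Bigr)\bigl(\chi(\alpha)F_k\otimes h^{[k]}\bigr)\\
=\chi_0F_k\otimes\Bigl(\Psi\Bigl(\frac{\opL_2-R}\delta\Bigr)h\Bigr)^{[k]}+\chi^-(\alpha)F_k\otimes h^{[k]}+o\bigl(\|F_k\|_2\|h^{[k]}\|_2\bigr)
\end{multline*}
in $L^2(G)$, as $k\to\infty$. Restricting $\chi(\alpha)F_k$ to $\{|z|\leq2,\ \Re z_2\geq1/2\}$ produces an error of the same type. Let $\tilde h$ be the tensor product of this restriction with $h^{[k]}$.

The second term on the right is bounded. Hence, if $A$ is large and $k$ is sufficiently large,
\[
\cM^\opL_{e_k+\sqrt k\cR,\sqrt k\delta}\,\tilde h\gtrsim A
\]
on at least half of $E_k'\times D_{k^{-1/4}}E$. This set has measure $\gtrsim\|F_k\|_2^2\|h^{[k]}\|_2^2\geq\|\tilde h\|_2^2$. We have thus obtained a test sequence for $\opL$ localised in $(\Sigma_0,\Sigma_1)$, where
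\[
\Sigma_0\subseteq\{\Re z_2\geq1/2\},\qquad\Sigma_1\subseteq\{|\Re z_2+1|\leq1/8\}.
\]

Let $\Omega$ be a closed ball in $\{|\Re z_2+1|\leq1/8\}$. Since $\Re z_2$ is a homomorphism, $\Re z_2\geq1/4$ on $\Omega\Sigma_1^{-1}\Sigma_0$. Corollary \ref{cor:div} gives $f\in C_c(G)$, supported in $\{\Re z_2\geq0\}$, with $S_*f=\infty$ almost everywhere on $\Omega$. Every other ball is obtained by translation and dilation.
\end{proof}

\section{Transplantation to compact manifolds}\label{s:mfd}

We now use the notation of Theorem \ref{thm:mfd}. The measure on $M$ is doubling for the Carnot--Carath\'eodory distance \cite{NSW}, so the Vitali covering theorem and the Lebesgue density theorem hold for its balls $B(x,r)$.

Let $x\in M_0$. We recall the nilpotent approximation at a regular point \cite{Bel}. There are a stratified group $G$, with first-layer basis $\hat X_1,\dots,\hat X_d$, and a chart $\psi$ from a neighbourhood of $0\in G$ to a neighbourhood of $x$, with the following properties. Let $\psi_r=\psi\circ D_r$, and let $m_r$ be the density of the measure of $M$ pulled back by $\psi_r$. Then, for a suitable Haar measure, as $r\to0$,
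\[
r\psi_r^*X_j\to\hat X_j,\qquad r^{-Q}m_r\to1
\]
locally uniformly with all derivatives. Moreover $\psi_r(B_5)\subseteq B(x,6r)\subseteq\psi_r(B_7)$ for small $r$. By compactness, $Q$ is bounded independently of $x$.

Since $x\in M_0$, the group $G$ has the free $2$-step group on $d\geq4$ generators as a quotient. So $\hat\opL=-\sum_j\hat X_j^2$ has a test sequence. We transplant it by the method of \cite{KST}.

\begin{lem}\label{lem:transplant}
There is $c>0$ with the following property. For all $x\in M_0$, $T>1$ and all sufficiently small $r$, there is $g_{x,r}\in C_c(B(x,6r))$ such that $\|g_{x,r}\|_\infty\leq1/T$, and $S_*g_{x,r}\geq T$ on a subset of $B(x,6r)$ of measure at least $c|B(x,6r)|$.
\end{lem}
\begin{proof}
Define a contraction $I_r:L^2(G)\to L^2(M)$ by $I_rg=(m_r^{-1/2}g)\circ\psi_r^{-1}$ on the image of the chart, and by $0$ elsewhere. For $u\in C_c^\infty(G)$ we have $\|r^2\opL I_ru-I_r\hat\opL u\|_2\to0$. Since $(1+\hat\opL)C_c^\infty(G)$ is dense in $L^2(G)$, it follows that
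\begin{equation}\label{eq:src}
\|F(r^2\opL)I_rg-I_rF(\hat\opL)g\|_2\to0\qquad\text{for all }g\in L^2(G)
\end{equation}
when $F(s)=(1+s)^{-1}$. The functions $F$ satisfying \eqref{eq:src} form a closed algebra. By the Stone--Weierstrass theorem, \eqref{eq:src} holds for all $F\in C_0([0,\infty))$.

By Lemma \ref{lem:transfer} and Proposition \ref{prp:spread}, for small $\eta$ there is $g\in C_c(B_5)$ with $\|g\|_\infty\leq\eta$ and $\cM^{\hat\opL}_{\cR,\delta}g\geq1/\eta$ on at least half of $B_1$. Put $g_{x,r}=r^{Q/2}I_rg$, and apply \eqref{eq:src} to the finitely many functions $F(s)=\Psi((s-R)/\delta)$, $R\in\cR$. For small $r$ we get $\|g_{x,r}\|_\infty\leq2\eta$, and $S_*g_{x,r}\gtrsim1/\eta$ on a subset of $\psi_r(B_1)$ of measure at least $r^Q|B_1|/4$. Since $|B(x,6r)|\leq2(7r)^Q|B_1|$, the lemma follows by taking $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mfd}]
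Let $Z\subseteq M_0$ be measurable and $T>1$. Apply Lemma \ref{lem:transplant} at the density points of $Z$, and then the Vitali covering theorem. We obtain finitely many continuous functions $g$, with disjoint supports and bounded by $1/T$, such that $\max_gS_*g\geq T$ on a subset $Z'\subseteq Z$ with $|Z'|\geq c|Z|/4$.

Repeat this step indefinitely, using $T=2^i$ at the $i$th step. Start with $Z=M_0$, and replace $Z$ with $Z\setminus Z'$ until $|Z|<1/2$. Then start again from $M_0$ and continue until $|Z|<1/4$, and so on. Almost every point of $M_0$ lies in infinitely many of the sets $Z'$.

Enumerate all the resulting functions as $g_1,g_2,\dots$, in order of construction. Then $\sup_lS_*g_l=\infty$ almost everywhere on $M_0$, and $\sum_lt_lg_l$ converges uniformly whenever $|t_l|\leq1$. Lemma \ref{lem:random}, whose proof applies unchanged on $M$, gives the required continuous function.
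\end{proof}

\begin{thebibliography}{99}
\bibitem{Ash} R. Ashurov, \emph{Generalized localization for spherical partial sums of multiple Fourier series}, arXiv:1901.03028.
\bibitem{Bel} A. Bella\"iche, \emph{The tangent space in sub-Riemannian geometry}, in: Sub-Riemannian Geometry, Progr. Math. 144, Birkh\"auser, 1996.
\bibitem{CRV} A. Carbery, J. L. Rubio de Francia and L. Vega, \emph{Almost everywhere summability of Fourier integrals}, J. London Math. Soc. 38 (1988).
\bibitem{CS} A. Carbery and F. Soria, \emph{Almost-everywhere convergence of Fourier integrals for functions in Sobolev spaces, and an $L^2$-localisation principle}, Rev. Mat. Iberoamericana 4 (1988).
\bibitem{Car} L. Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. 116 (1966).
\bibitem{CDY} P. Chen, X. T. Duong and L. Yan, \emph{Almost everywhere convergence of spectral sums for self-adjoint operators}, arXiv:2109.01778.
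\bibitem{Chr} M. Christ, \emph{$L^p$ bounds for spectral multipliers on nilpotent groups}, Trans. Amer. Math. Soc. 328 (1991).
\bibitem{CW} R. R. Coifman and G. Weiss, \emph{Transference Methods in Analysis}, CBMS Regional Conf. Ser. Math. 31, Amer. Math. Soc.
\bibitem{FS} G. B. Folland and E. M. Stein, \emph{Hardy Spaces on Homogeneous Groups}, Princeton Univ. Press, 1982.
\bibitem{GJ} R. Garg and K. Jotsaroop, \emph{Localisation of spectral sums corresponding to the sub-Laplacian on the Heisenberg group}, arXiv:1804.02837.
\bibitem{GM} D. Gorges and D. M\"uller, \emph{Almost everywhere convergence of Bochner--Riesz means on the Heisenberg group and fractional integration on the dual}, Proc. London Math. Soc. 85 (2002).
\bibitem{HM} A. D. Horwich and A. Martini, \emph{Almost everywhere convergence of Bochner--Riesz means on Heisenberg-type groups}, arXiv:1908.04049.
\bibitem{Hul} A. Hulanicki, \emph{A functional calculus for Rockland operators on nilpotent Lie groups}, Studia Math. 78 (1984).
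\bibitem{Kar} G. A. Karagulyan, \emph{On unboundedness of maximal operators for directional Hilbert transforms}, Proc. Amer. Math. Soc. 135 (2007).
\bibitem{KS} B. S. Kashin and A. A. Saakyan, \emph{Orthogonal Series}, Amer. Math. Soc., 1989.
\bibitem{Kato50} T. Kato, \emph{On the adiabatic theorem of quantum mechanics}, J. Phys. Soc. Japan 5 (1950).
\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.
\bibitem{KST} C. E. Kenig, R. J. Stanton and P. A. Tomas, \emph{Divergence of eigenfunction expansions}, J. Funct. Anal. 46 (1982).
\bibitem{Mar} A. Martini, \emph{Spectral theory for commutative algebras of differential operators on Lie groups}, J. Funct. Anal. 260 (2011).
\bibitem{MM} G. Mauceri and S. Meda, \emph{Vector-valued multipliers on stratified groups}, Rev. Mat. Iberoamericana 6 (1990).
\bibitem{MMP} C. Meaney, D. M\"uller and E. Prestini, \emph{A.e. convergence of spectral sums on Lie groups}, Ann. Inst. Fourier 57 (2007).
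\bibitem{MT} T. S. Motzkin and O. Taussky, \emph{Pairs of matrices with property L}, Trans. Amer. Math. Soc. 73 (1952).
\bibitem{MNSS} D. M\"uller, L. Niedorf, A. Seeger and B. Stovall, \emph{Bochner--Riesz means on the Heisenberg group}, arXiv:2607.02189.
\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields I}, Acta Math. 155 (1985).
\bibitem{Singh} J. Singh, \emph{Stein's square function associated with the Bochner--Riesz means on M\'etivier groups and its applications}, arXiv:2604.27931.
\bibitem{St} E. M. Stein, \emph{On limits of sequences of operators}, Ann. of Math. 74 (1961).
\end{thebibliography}

\end{document}
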